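# Sparsifying $\ell_p$ Norms with Few Terms and Linear-Size Embeddings of Subspaces of $L_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many terms of a sum $\sum_j|\langle a_j,x\rangle|^p$ on $\mathbb R^n$ must be kept, with new weights, to preserve it within a factor $1\pm\varepsilon$ at every $x$. For $0<p\le2$ we show that $O(n/(p^2\varepsilon^2))$ terms suffice. Hence every $n$-dimensional subspace of $L_p$ embeds almost isometrically into $\ell_p^N$ with $N$ linear in $n$, which was known only for $p=1$ and $p=2$. For $p>3$ we show that $O_p(n^{p/2}/\varepsilon^6)$ terms suffice. Both bounds have the optimal order in $n$.

## 1 Introduction

We prove a *linear-size sparsification theorem* for $\ell_p$ norms, with consequences in Banach space geometry and approximation theory. Let $N_p(n,\varepsilon)$ be the least $N$ such that every $n$-dimensional subspace of $L_p$ embeds into $\ell_p^N$ with distortion $1+\varepsilon$. Clearly $N_p\ge n$, and for $p>2$ Euclidean subspaces require order $n^{p/2}$ coordinates [BDGJN77]. Upper bounds that match up to logarithmic factors date from the 1980s. Whether those factors are necessary is a long-standing question; see the survey [JS01].

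For fixed $p$ and $\varepsilon$, the best earlier bounds known to us are the following. They refine work of Schechtman [Sch87] and of Bourgain, Lindenstrauss and Milman [BLM89].

| Exponent | Earlier bound | This paper |
|---|---|---|
| $0<p<1$ | $n\log n\,(\log\log n)^2$ [SZ01, Zva00] | $n$ |
| $p=1$ | $n$ [RR26] | $n$ |
| $1<p<2$ | $n\log n\,(\log\log n)^2$ [Tal95] | $n$ |
| $2<p\le3$ | $n^{p/2}\log n$ [BLM89] | no improvement |
| $p>3$, not an even integer | $n^{p/2}\log n$ [BLM89] | $n^{p/2}$ |
| $p$ an even integer | $n^{p/2}$ [BSS12, Sch11] | $n^{p/2}$ |

The bounds with logarithms come from sampling coordinates at random. Independent sampling cannot avoid the logarithm, since it takes order $n\log n$ draws to see every coordinate of $\ell_p^n$.

Our proof for $p>3$ parallels the argument by which Barman and Echenique [BE19] shrink blocking coalitions in an exchange economy. The vectors in a convex combination may be arbitrarily long, so they first replace them by bounded ones, through an extremal choice and a curvature inequality. The approximate Carathéodory theorem then turns the combination into a small coalition, and a slack term absorbs the error. The size of the coalition does not depend on the size of the economy. We need the same independence from the number of terms.

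For $p>3$ we use analogues of both steps: we bound the vectors and then represent each test point $x$ by a small coalition of them. For $p\le2$ we use an extremal choice, a curvature inequality and a slack, and round by partial coloring.

The closest result to ours is that of Reis and Rothvoss [RR26], who settled $p=1$ by removing the logarithm from Talagrand's bound [Tal90]. We owe them the outline of Section 3: bound the measure of a one-sided set of perturbations, symmetrize it, and find a partial coloring. Their measure bound concerns zonotopes, which correspond to $p=1$. Ours comes from a random trigonometric sum and treats all $p\le2$ at once.

That bound combines two known devices. One is to translate a maximizer to the origin, which we recall from work on sparsifiers over finite abelian groups [BKMT26]. The other is to estimate a contact set through a Jacobian, as in the Alexandrov–Bakelman–Pucci principle and the Kac–Rice formula.

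### 1.1 Informal statement of our results

Our main result (Theorem 3.2) says that, for $0<p\le2$, any sum of $p$-th powers of linear forms in $n$ variables is approximated everywhere by a weighted subsum with $O(n/(p^2\varepsilon^2))$ terms. The proof never works with $|y|^p$ directly. It controls sums of the function $1-\cos y$, with a slack built from $\log(1+y^2)$. Averaging over dilations turns both functions into multiples of $|y|^p$.

Our second result (Theorem 4.1) gives the order $n^{p/2}$ for every $p>3$. After the bounding step, most vectors are correlated with only boundedly many others. The small coalitions therefore split into connected pieces. The number of possible pieces of each size is linear in the number of terms, and this removes the logarithm.

Appendix A derives the bounds on $N_p(n,\varepsilon)$, as well as weighted sampling inequalities of the kind studied in [KKLT22]. Our proofs establish existence and do not give polynomial-time algorithms. The range $2<p\le3$ remains open.

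## 2 Notation and Preliminaries

**Notational conventions.** We write $|x|$ for the Euclidean norm and $\gamma$ for the standard Gaussian measure. The symbol $C_p$ denotes a constant that depends only on $p$ and may change between occurrences.

**Sparsifiers.** Let $a_1,\dots,a_m\in\mathbb R^n$ and $p>0$. An *$\varepsilon$-sparsifier* is a vector $w\in\mathbb R_+^m$ such that, for all $x\in\mathbb R^n$,
$$(1-\varepsilon)\sum_j|\langle a_j,x\rangle|^p\le\sum_jw_j|\langle a_j,x\rangle|^p\le(1+\varepsilon)\sum_j|\langle a_j,x\rangle|^p .$$
Its *size* is the number of its nonzero entries.

**Isotropic systems.** Numbers $c_j>0$ and unit vectors $u_j\in\mathbb R^n$, $j\in[m]$, form an *isotropic system* if $\sum_jc_ju_ju_j^T=I$. Taking traces gives $\sum_jc_j=n$. The next lemma is due to Lewis [Lew78], and to [SZ01] for $p<1$. A proof appears in Appendix B.

**Lemma 2.1 (Change of density).** *Let $p>0$ and let the nonzero vectors $a_j$ span $\mathbb R^n$. There are an invertible matrix $T$ and an isotropic system such that $|\langle a_j,T^Tx\rangle|^p=c_j|\langle u_j,x\rangle|^p$ for all $j$ and $x$.*

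**Classical inequalities.** We use the following three results.

- *Brascamp–Lieb inequality* [Bal89]. For an isotropic system and integrable $f_j\ge0$,
$$\int_{\mathbb R^n}\prod_jf_j(\langle u_j,x\rangle)^{c_j}\,dx\le\prod_j\Big(\int_{\mathbb R} f_j\Big)^{c_j}.$$
The choice $f_j(y)=e^{-\pi t_j^2y^2}$, with $t_j>0$, gives
$$\det\Big(\sum_jt_j^2c_ju_ju_j^T\Big)\ge\prod_jt_j^{2c_j}.\tag{1}$$
- *Prékopa's theorem* [Pré73]. Marginals of log-concave functions are log-concave.
- *Šidák's inequality* [Šid67]. For countably many slabs $S_k=\{g:|\langle g,z_k\rangle|\le r_k\}$, we have $\gamma(\bigcap_k S_k)\ge\prod_k\gamma(S_k)$.

**Partial colorings.** We round with the pigeonhole argument of Gluskin and Giannopoulos [Glu89, Gia97]. It too is proved in Appendix B.

**Lemma 2.2 (Partial coloring).** *Let $Q\subseteq\mathbb R^m$ be closed, convex and symmetric, and let $d\in\mathbb R^m$ satisfy $\gamma(Q)e^{-|d|^2/2}>e^{-m/8}$. Then there is $\chi\in\{-1,0,1\}^m$, with at least $m/8$ entries equal to $-1$, such that $(\chi_jd_j)_j\in Q$.*

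## 3 A Linear-Size Sparsification Theorem

We first recall the classical bound [Tal95].

**Theorem 3.1 (Talagrand).** *For $1<p<2$ and $n\ge3$, we have $N_p(n,\varepsilon)\le C(p,\varepsilon)\,n\log n\,(\log\log n)^2$.*

Our result removes the logarithmic factors, with a constant that is uniform over $1\le p\le2$.

**Theorem 3.2 (Main Result).** *Let $0<p\le2$ and $0<\varepsilon<1$. Any vectors $a_1,\dots,a_m\in\mathbb R^n$ have an $\varepsilon$-sparsifier of size at most*
$$2\cdot10^8\,\frac{n}{p^2\varepsilon^2}.$$

Section 3.1 shows that a Gaussian perturbation of the weights satisfies a one-sided error bound with a probability that does not decay with $m$. Section 3.2 makes the bound two-sided. Section 3.3 rounds and iterates.

### 3.1 Bounded Maximizers

Fix an isotropic system. Our slack is the function
$$\Psi(x):=\sum_jc_j\log\big(1+\langle u_j,x\rangle^2\big).$$
It tends to infinity with $|x|$, and it satisfies
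$$\Psi(v+x)+\Psi(v-x)-2\Psi(v)\le2\Psi(x),\qquad \operatorname{tr}\nabla^2\Psi\le2n,\qquad\int_{\mathbb R^n} e^{-\Psi}\le\pi^n.\tag{2}$$
The first inequality follows from
$$(1+(a+b)^2)(1+(a-b)^2)\le(1+a^2+b^2)^2\le(1+a^2)^2(1+b^2)^2.$$
The second holds because $\log(1+y^2)$ has second derivative at most $2$. The third is the Brascamp–Lieb inequality for $f_j(y)=1/(1+y^2)$.

For $t\in(0,1]^m$, write $s_j:=t_j\sqrt{c_j}$, so that $|s|^2\le n$. Define the closed convex set
$$K_t:=\Big\{g\in\mathbb R^m:\ \sum_js_jg_j\big(1-\cos\langle u_j,x\rangle\big)\ge-\Psi(x)\ \text{ for all }x\in\mathbb R^n\Big\}.$$

**Lemma 3.3.** *For every $t\in(0,1]^m$, we have $\gamma(K_t)\ge e^{-22n}\prod_jt_j^{2c_j}$.*

*Proof.* For $z\in\mathbb C^m=\mathbb R^{2m}$, put
$$X_z(x):=\operatorname{Re}\sum_js_jz_je^{-i\langle u_j,x\rangle}.$$
This function is bounded, so $X_z-\Psi$ has a global maximizer $v$. Define $\xi,h\in\mathbb R^m$ by $z_je^{-i\langle u_j,v\rangle}=\xi_j+ih_j$. Then
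$$X_z(v+x)=\sum_js_j\big(\xi_j\cos\langle u_j,x\rangle+h_j\sin\langle u_j,x\rangle\big).\tag{3}$$

*Consequences of maximality.* Comparing $v$ with $v\pm x$ and using (2), we get
$$2X_z(v)-X_z(v+x)-X_z(v-x)\ge-2\Psi(x)\quad\text{for all }x.$$
By (3), this says exactly that $\xi\in K_t$.

Let $B$ be the $n\times m$ matrix with columns $s_ju_j$; it has rank $n$. The first-order condition at $v$ is $Bh=\nabla\Psi(v)$. Hence $h=\eta(v)+\zeta$, where $\zeta\in\ker B$ and
$$\eta(v):=B^T(BB^T)^{-1}\nabla\Psi(v)\in(\ker B)^\perp.$$

The second-order condition says that
$$H:=\nabla^2\Psi(v)+\sum_js_j\xi_ju_ju_j^T$$
is positive semidefinite. Applying $y\le e^{y-1}$ to its eigenvalues gives $0\le\det H\le e^{\operatorname{tr}H-n}\le e^{n+\langle s,\xi\rangle}$.

Finally, comparing $v$ with the origin gives $X_z(v)-X_z(0)-\Psi(v)\ge0$. Add this quantity to the last exponent and evaluate it by (3). We obtain
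$$|\det H|\le\exp\big(n+\langle\alpha,\xi\rangle+\langle\omega,h\rangle-\Psi(v)\big),\tag{4}$$
where $\alpha_j:=s_j(2-\cos\langle u_j,v\rangle)$ and $\omega_j:=s_j\sin\langle u_j,v\rangle$. These vectors depend only on $v$, and they satisfy $|\alpha|^2\le9n$ and $|\omega|^2\le n$.

*Change of variables.* Define a smooth map between spaces of real dimension $2m$ by
$$\Theta:\mathbb R^m\times\ker B\times\mathbb R^n\to\mathbb C^m,\qquad \Theta(\xi,\zeta,v)_j:=\big(\xi_j+i(\eta_j(v)+\zeta_j)\big)e^{i\langle u_j,v\rangle}.$$
Let $\mathcal S$ be the closed set of triples for which $v$ maximizes $X_{\Theta(\xi,\zeta,v)}-\Psi$. We have shown that $\Theta(\mathcal S)=\mathbb C^m$, and that $\xi\in K_t$ and (4) hold on $\mathcal S$.

To compute the Jacobian, multiply the $j$-th coordinate of $d\Theta$ by $e^{-i\langle u_j,v\rangle}$, which is a rotation. The real and imaginary parts become
$$d\xi_j-h_j\langle u_j,dv\rangle\qquad\text{and}\qquad d\zeta_j+d\eta_j+\xi_j\langle u_j,dv\rangle .$$
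Split the imaginary part along $\ker B\oplus(\ker B)^\perp$. The differential is then block triangular, with identity blocks for $\xi$ and $\zeta$. Applying $B$ to the imaginary part gives $H\,dv$, and $B$ multiplies volumes in $(\ker B)^\perp$ by $\det(BB^T)^{1/2}$. By (1),
$$|\det d\Theta|=\frac{|\det H|}{\det(BB^T)^{1/2}}\le|\det H|\prod_jt_j^{-c_j}.$$

Also, $|\Theta|^2=|\xi|^2+|\zeta|^2+|\eta(v)|^2$. By the area formula, the integral of the Gaussian density over $\Theta(\mathcal S)$ is at most the integral of its pullback, times the Jacobian, over $\mathcal S$. Together with (4), this gives
$$1\le\frac{e^n\prod_jt_j^{-c_j}}{(2\pi)^{n/2}}\int_{\mathbb R^n}e^{-\Psi(v)}\Big(\int_{K_t}e^{\langle\alpha,\xi\rangle}d\gamma(\xi)\Big)\Big(\int_{\ker B}e^{\langle\omega,\eta+\zeta\rangle-|\eta|^2/2}d\gamma(\zeta)\Big)dv.$$

*The three integrals.* By Cauchy–Schwarz, the integral over $\xi$ is at most $\gamma(K_t)^{1/2}e^{|\alpha|^2}\le\gamma(K_t)^{1/2}e^{9n}$.

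Write $\omega=\omega'+\omega''$ with $\omega'\in\ker B$ and $\omega''\perp\ker B$. The integral over $\zeta$ equals
$$\exp\big(|\omega'|^2/2+\langle\omega'',\eta\rangle-|\eta|^2/2\big)\le e^{|\omega|^2/2}\le e^{n/2}.$$

The remaining integral over $v$ is at most $\pi^n$, by (2). Since $e^{10.5}\sqrt{\pi/2}<e^{11}$, we conclude that $1\le e^{11n}\gamma(K_t)^{1/2}\prod_jt_j^{-c_j}$. ∎

### 3.2 Lemma for Two-Sided Errors

We will symmetrize $K_t$ about its barycenter. The slack absorbs the resulting shift only if every coordinate of the barycenter is suitably bounded. A fixed-point choice of $t$ ensures this.

**Lemma 3.4.** *There are $t\in(0,1]^m$ with $\sum_jc_j/t_j^2\le2n$, and a closed convex symmetric set $Q$ with $\gamma(Q)\ge e^{-46n}$, such that*
$$\Big|\sum_jt_j\sqrt{c_j}\,g_j\big(1-\cos\langle u_j,x\rangle\big)\Big|\le22\,\Psi(x)\qquad\text{for all }g\in Q,\ x\in\mathbb R^n.$$

*Proof.* Let $\beta(t):=\gamma(K_t)^{-1}\int_{K_t}g\,d\gamma$. The substitution $y_j=t_jg_j$ turns both integrals into integrals over a set that does not depend on $t$. So $\beta$ is continuous on $(0,1]^m$, by dominated convergence. Lemma 3.3 and Proposition 3.5(a) below give
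$$|\beta(t)|^2\le44n+2\sum_jc_j\log(1/t_j^2).\tag{5}$$

Consider the continuous map
$$F(t)_j:=\frac{\sqrt{c_j}}{\max\{\sqrt{c_j},\ |\beta_j(t)|/7\}}.$$
On $[\tau,1]^m$ we have $|\beta|^2\le44n+4n\log(1/\tau)$. Hence $F$ maps this cube into itself when $\tau>0$ is small enough. By Brouwer's theorem, $F$ has a fixed point $t$. Write $\beta:=\beta(t)$. Then
$$t_j|\beta_j|\le7\sqrt{c_j}\qquad\text{and}\qquad c_j/t_j^2\le c_j+\beta_j^2/49.\tag{6}$$

Put $A:=\sum_jc_j(t_j^{-2}-1)$, so that $\sum_jc_j\log(1/t_j^2)\le A$. By (5) and (6), $49A\le44n+2A$. Therefore $A\le n$, which is the first claim. It also follows that $\gamma(K_t)\ge e^{-23n}$.

Let $Q$ be the set of all $g$ such that both points $\beta\pm g/\sqrt2$ lie in $K_t$. Proposition 3.5(b) gives $\gamma(Q)\ge e^{-46n}$. For $g\in Q$, the definition of $K_t$ and (6) give
$$\frac1{\sqrt2}\Big|\sum_js_jg_j\big(1-\cos\langle u_j,x\rangle\big)\Big|\le\Psi(x)+7\sum_jc_j\big(1-\cos\langle u_j,x\rangle\big).$$
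Since $1-\cos y\le\min\{y^2/2,2\}\le2\log(1+y^2)$, the right side is at most $15\Psi(x)$. Finally, $15\sqrt2<22$. ∎

The proof used the following facts. Part (b) is the Gaussian form of an inequality of Milman and Pajor [MP00].

**Proposition 3.5.** *Let $K\subseteq\mathbb R^m$ be closed and convex, with $\gamma(K)>0$ and Gaussian barycenter $\beta$. Then*

*(a) $|\beta|^2\le2\log(1/\gamma(K))$;*

*(b) $\gamma\{g:\ \beta+g/\sqrt2\in K\text{ and }\beta-g/\sqrt2\in K\}\ge\gamma(K)^2$.*

*Proof.* Let $G,G'$ be independent standard Gaussian vectors. Jensen's inequality gives
$$e^{|\beta|^2}\le\mathbb E\big[e^{\langle\beta,G\rangle}\mid G\in K\big]\le e^{|\beta|^2/2}/\gamma(K),$$
which is (a).

For (b), let $J(a)$ be the Gaussian measure of the set of $g$ with both $a\pm g/\sqrt2\in K$. By Prékopa's theorem, $J$ is log-concave. The vector $M:=(G+G')/2$ is independent of the standard Gaussian vector $(G-G')/\sqrt2$. Condition on the event $\mathcal E:=\{G,G'\in K\}$. Then $M$ has mean $\beta$, and it has density $J/\gamma(K)^2$ with respect to its unconditional law. Hence
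$$\log J(\beta)\ge\mathbb E[\log J(M)\mid\mathcal E]\ge\log\big(\gamma(K)^2\big).$$
The first step is Jensen's inequality, and the second is the nonnegativity of relative entropy. ∎

### 3.3 Proof of Theorem 3.2

Consider first an isotropic system with $m\ge800n$. Take $t$ and $Q$ from Lemma 3.4, and set
$$\delta:=4\sqrt{n/m},\qquad d_j:=\frac{\sqrt{c_j}}{\delta t_j}.$$
Then $|d|^2/2\le m/16$ and $\gamma(Q)>e^{-m/16}$. Lemma 2.2 provides $\chi\in\{-1,0,1\}^m$, with at least $m/8$ entries equal to $-1$, such that
$$\Big|\sum_j\chi_jc_j\big(1-\cos\langle u_j,x\rangle\big)\Big|\le88\sqrt{n/m}\ \Psi(x)\qquad\text{for all }x.\tag{7}$$

For $0<p<2$, the number $A_p:=\int_0^\infty(1-\cos r)r^{-1-p}dr$ is finite and positive. Scaling, together with the identity $\log(1+y^2)=2\int_0^\infty(1-\cos ry)e^{-r}r^{-1}dr$, gives
$$\int_0^\infty\frac{1-\cos ry}{r^{1+p}}\,dr=A_p|y|^p,\qquad\int_0^\infty\frac{\log(1+r^2y^2)}{r^{1+p}}\,dr=2\Gamma(p)A_p|y|^p.$$
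Replace $x$ by $rx$ in (7) and integrate against $r^{-1-p}dr$. Since $\Gamma(p)\le2/p$,
$$\Big|\sum_j\chi_jc_j|\langle u_j,x\rangle|^p\Big|\le\frac{352}p\sqrt{\frac nm}\ \sum_jc_j|\langle u_j,x\rangle|^p.\tag{8}$$
For $p=2$, inequality (8) follows by replacing $x$ by $rx$ in (7), dividing by $r^2$ and letting $r\to0$.

Now take any $m\ge800n$ nonzero vectors in $\mathbb R^n$, and apply Lemma 2.1 in their span. By (8), the weights $1+\chi_j$ form a sparsifier of size at most $7m/8$, with error at most $(352/p)\sqrt{n/m}$.

Let $N:=2\cdot10^8n/(p^2\varepsilon^2)$. Discard zero vectors and start with unit weights. While more than $N$ weights are nonzero, apply the preceding step to the nonzero vectors $w_j^{1/p}a_j$ and multiply the weights. The size falls by a factor of at least $8/7$ each time, so the errors sum to at most
$$\frac{352}p\sqrt{\frac nN}\ \sum_{k\ge0}(7/8)^{k/2}\le\frac{5632}p\sqrt{\frac nN}<\frac\varepsilon2 .$$
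The final sum therefore lies between $1-\varepsilon/2$ and $e^{\varepsilon/2}\le1+\varepsilon$ times the original one. ∎

## 4 Sparsification for Large Exponents

This section obtains the optimal order in $n$ for all $p>3$.

**Theorem 4.1 (Large Exponents).** *Let $p>3$ and $0<\varepsilon<1$. Any vectors $a_1,\dots,a_m\in\mathbb R^n$ have an $\varepsilon$-sparsifier of size at most $C_p\,n^{p/2}/\varepsilon^6$.*

Fix an isotropic system with $\rho:=m/(2n^{p/2})\ge3$. Define
$$b_j:=\Big(\frac{mc_j}{2n}\Big)^{1/p}u_j,\qquad\|x\|^p:=\frac1\rho\sum_{j=1}^m|\langle b_j,x\rangle|^p=n^{p/2}\sum_j\frac{c_j}n|\langle u_j,x\rangle|^p.$$
Jensen's inequality gives $\|x\|\ge|x|$. Since $\sum_jc_j=n$, the set $U:=\{j:|b_j|\le1\}$ has at least $m/2$ elements.

### 4.1 Bounded Hull

A vector $b_j$ can be very long in the norm $\|\cdot\|$, and it may then be correlated with very many others. As in [BE19], we replace each vector by a bounded one through an extremal problem.

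**Lemma 4.2.** *For $0<\lambda\le1$, there are vectors $v_j$, $j\in U$, with $|v_j|\le1$ such that*

*(a) $|\langle v_j-b_j,x\rangle|\le\lambda\|x\|$ for all $x$;*

*(b) at most $m\rho\,e^{C_p/\lambda}$ ordered pairs $(j,k)$ satisfy $|\langle v_j,v_k\rangle|>2\lambda^2$.*

*Proof.* For $r\ge0$, put $\theta_r:=\lambda2^{-r}$. Let $y_{j,r}$ minimize $\frac12|y-b_j|^2+\theta_r\|y\|$, and let $V_{j,r}\in[0,\frac12]$ be the minimum value. By optimality, $(b_j-y_{j,r})/\theta_r$ is a subgradient of the norm at $y_{j,r}$. Hence
$$|\langle b_j-y_{j,r},x\rangle|\le\theta_r\|x\|\quad\text{for all }x.\tag{9}$$
Also $\langle b_j-y_{j,r},y_{j,r}\rangle\ge0$, so $|y_{j,r}|\le1$.

Testing problem $r+1$ at $y_{j,r}$ gives $V_{j,r+1}\le V_{j,r}-\frac12\theta_r\|y_{j,r}\|$. Therefore
$$\sum_{r\ge0}\theta_r\|y_{j,r}\|\le1.\tag{10}$$

Let $R:=\lceil2/\lambda\rceil$ and $v_j:=\frac1R\sum_{r<R}y_{j,r}$. Part (a) follows from (9). For $r\ge r'$, inequality (9) also gives
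$$|\langle y_{j,r},y_{k,r'}\rangle|\le|\langle b_j,y_{k,r'}\rangle|+2^{r'-r}\theta_{r'}\|y_{k,r'}\|.$$
By (10), the last terms sum to at most $2$ over all pairs $r\ge r'$. For $r<r'$, exchange the roles of $j$ and $k$. Thus
$$|\langle v_j,v_k\rangle|\le\frac4{R^2}+\max_{r<R}\max\big\{|\langle b_j,y_{k,r}\rangle|,\ |\langle b_k,y_{j,r}\rangle|\big\}.$$

We have $4/R^2\le\lambda^2$, so the maximum exceeds $\lambda^2$ for every pair counted in (b). For fixed $k$ and $r<R$, (10) gives $\|y_{k,r}\|\le2^R/\lambda$. By the definition of the norm, at most $\rho(2^R/\lambda^3)^p$ indices $j$ satisfy $|\langle b_j,y_{k,r}\rangle|>\lambda^2$. The number of pairs is therefore at most $2mR\rho(2^R/\lambda^3)^p\le m\rho\,e^{C_p/\lambda}$. ∎

### 4.2 Lemma for Small Coalitions

A *coalition* $J$ is a finite list of signed indices $(\sigma,k)$, with $\sigma=\pm1$ and repetitions allowed. Given $\lambda$ and vectors $v_k$, write $y_J:=\lambda\sum_{(\sigma,k)\in J}\sigma v_k$. We use approximate Carathéodory rounding in its greedy form, which is Novikoff's perceptron argument [Nov62].

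**Lemma 4.3.** *Let $|v_j|\le1$ for all $j$ in an index set $W$, and let $|x|\le1$. There is a coalition $J$ of at most $\lambda^{-2}$ signed indices from $W$ such that $|\langle v_j,x-y_J\rangle|\le\lambda$ for all $j\in W$.*

*Proof.* Start with the empty list. While some signed index has $\langle\sigma v_k,x-y_J\rangle>\lambda$, append it. Each step lowers $|x-y_J|^2$ by more than $2\lambda^2-\lambda^2=\lambda^2$, and this quantity starts at most $1$. ∎

### 4.3 Proof of Theorem 4.1

Put $\kappa:=\rho^{-1/6}$. For each *level* $q=0,1,\dots$, define
$$\tau_q:=2^{-q},\qquad\lambda_q:=\kappa\tau_q/16,\qquad\varphi_q(y):=\min\{|y|,\tau_q\}^p-\min\{|y|,\tau_q/2\}^p.$$
Then $\sum_q\varphi_q(y)=|y|^p$ for $|y|\le1$. The function $\varphi_q$ vanishes for $|y|\le\tau_q/2$, takes values in $[0,\tau_q^p]$, and is $p\tau_q^{p-1}$-Lipschitz.

*The graphs.* At level $q$, apply Lemma 4.2 with $\lambda=\lambda_q$ to obtain vectors $v_j^q$. Join $j$ and $k$ if $|\langle v^q_j,v^q_k\rangle|>2\lambda_q^2$. At most $m2^{-q-3}$ indices have degree above $2^{q+3}\rho\,e^{C_p/\lambda_q}$. Deleting these indices for all $q$ leaves a set $W\subseteq U$ of size $m_0\ge m/4$.

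Let $\mathcal N_q(j)$ consist of $j$ and its neighbors in $W$. For $j\in W$, this set has at most $D_q:=1+2^{q+3}\rho\,e^{C_p/\lambda_q}$ elements. Put
$$H_q:=\log(2\lambda_q^{-2}D_q^2)+q+5\le C_p\,\lambda_q^{-1}\log\rho.$$

*Connected coalitions.* Consider a coalition $J$ from $W$ whose length $|J|$ is between $1$ and $\lambda_q^{-2}$. Call it *connected at level $q$* if the neighborhood of each entry after the first meets the neighborhood of an earlier entry. There are at most $m_0(2\lambda_q^{-2}D_q^2)^r$ connected coalitions of length $r$.

Let $\mathcal N_q(J)$ be the union of the neighborhoods of the entries of $J$, and form $y_J$ from $\lambda_q$ and the vectors $v_k^q$. Define $z_{q,J}\in\mathbb R^W$ to have $j$-th coordinate $\varphi_q(\langle v_j^q,y_J\rangle)$ for $j\in\mathcal N_q(J)$, and $0$ elsewhere.

*The coloring.* Let $Q$ be the set of $g\in\mathbb R^W$ such that
$$|\langle g,z_{q,J}\rangle|\le|z_{q,J}|\sqrt{2|J|H_q}$$
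for every level $q$ and every $J$ connected at that level. A standard Gaussian vector violates one such constraint with probability at most $e^{-|J|H_q}$. These probabilities sum to at most
$$m_0\sum_{q\ge0}\sum_{r\ge1}e^{-r(q+5)}\le4e^{-5}m_0<m_0/32.$$
Šidák's inequality and the bound $1-y\ge e^{-2y}$ on $[0,\frac12]$ give $\gamma(Q)\ge e^{-m_0/16}$.

Apply Lemma 2.2 with all $d_j=1/4$. We obtain $\chi\in\{-1,0,1\}^W\cap4Q$ with at least $m/32$ entries equal to $-1$. Extend $\chi$ by zero outside $W$.

*The error at one level.* Fix $x$ with $\|x\|=1$, and write $f_j:=\langle b_j,x\rangle$. Then $|f_j|\le1$ on $W$ and $\sum_j|f_j|^p=\rho$. Let $n_q$ be the number of $j\in W$ with $|f_j|>\tau_q/4$. Summing a geometric series for each $j$ gives
$$\sum_q\tau_q^pn_q\le2\cdot4^p\rho.\tag{11}$$

Fix $q$ and apply Lemma 4.3 to $x$ and the vectors $v_j^q$, $j\in W$. Split the resulting coalition into components, linking two entries when their neighborhoods meet. After reordering, the components are connected coalitions $J_1,J_2,\dots$. Their total length is at most $\lambda_q^{-2}$, and the sets $\mathcal N_q(J_l)$ are disjoint.

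Put $\tilde f_j:=\langle v_j^q,y_{J_l}\rangle$ for $j\in\mathcal N_q(J_l)$, and $\tilde f_j:=0$ on the rest of $W$. Every entry omitted from $\tilde f_j$ is a non-neighbor of $j$. The omitted entries therefore contribute at most $\lambda_q\cdot\lambda_q^{-2}\cdot2\lambda_q^2=2\lambda_q$ in total. With Lemmas 4.2(a) and 4.3, this gives
$$|\tilde f_j-f_j|\le4\lambda_q=\kappa\tau_q/4\qquad\text{for all }j\in W.$$

In particular, $\varphi_q(f_j)=\varphi_q(\tilde f_j)=0$ unless $|f_j|>\tau_q/4$. The vector $(\varphi_q(\tilde f_j))_{j\in W}$ is the sum of the disjointly supported vectors $z_{q,J_l}$, so $\sum_l|z_{q,J_l}|^2\le\tau_q^{2p}n_q$. Using $\chi\in4Q$, Cauchy–Schwarz and (11),
$$\Big|\sum_{j\in W}\chi_j\varphi_q(\tilde f_j)\Big|\le4\sqrt{2\lambda_q^{-2}H_q}\ \sqrt{\tau_q^{2p}n_q}\le C_p\,\kappa^{-3/2}\tau_q^{(p-3)/2}\sqrt{\rho\log\rho}.\tag{12}$$
By the Lipschitz bound, replacing $\tilde f_j$ by $f_j$ changes the left side by at most $p\kappa\tau_q^pn_q/4$.

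*Summing and iterating.* Since $p>3$, the series $\sum_q\tau_q^{(p-3)/2}$ converges. By (11) and (12),
$$\frac1\rho\Big|\sum_j\chi_j|f_j|^p\Big|\le C_p\Big(\kappa+\kappa^{-3/2}\sqrt{\frac{\log\rho}\rho}\Big)\le C_p\,\rho^{-1/6}.$$

By homogeneity and Lemma 2.1, any $m\ge6n^{p/2}$ nonzero vectors in $\mathbb R^n$ thus have a sparsifier $(1+\chi_j)_j$ of size at most $31m/32$, with error at most $C_p(n^{p/2}/m)^{1/6}$. Iterate as in Section 3.3 until at most $N\ge6n^{p/2}$ terms remain. The errors sum to at most $C_p(n^{p/2}/N)^{1/6}$. This is below $\varepsilon/2$ when $N$ is a large enough multiple, depending only on $p$, of $n^{p/2}/\varepsilon^6$. ∎

**Remark 4.1.** The hypothesis $p>3$, rather than $p>2$, is used only to sum (12). A coalition has up to $\lambda^{-2}$ entries, and naming each entry takes about $\lambda^{-1}$ bits. We do not know how to lower the product $\lambda^{-3}$.

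## References

- [Bal89] K. Ball. Volumes of sections of cubes and related problems. *GAFA Seminar*, 1989.
- [BDGJN77] G. Bennett, L. Dor, V. Goodman, W. Johnson, C. Newman. On uncomplemented subspaces of $L_p$, $1<p<2$. *Israel J. Math.*, 1977.
- [BE19] S. Barman, F. Echenique. The Edgeworth conjecture with small coalitions and approximate equilibria in large economies. arXiv, 2019.
- [BKMT26] A. Basu, P. Kothari, R. Meka, S. Tudose. Optimal sparsifiers for abelian Cayley graphs. Preprint, 2026 (cited from memory).
- [BLM89] J. Bourgain, J. Lindenstrauss, V. Milman. Approximation of zonoids by zonotopes. *Acta Math.*, 1989.
- [BSS12] J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. *SIAM J. Comput.*, 2012.
- [Gia97] A. Giannopoulos. On some vector balancing problems. *Studia Math.*, 1997.
- [Glu89] E. Gluskin. Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces. *Math. USSR Sbornik*, 1989.
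- [JS01] W. Johnson, G. Schechtman. Finite dimensional subspaces of $L_p$. *Handbook of the Geometry of Banach Spaces I*, 2001.
- [KKLT22] B. Kashin, E. Kosov, I. Limonova, V. Temlyakov. Sampling discretization and related problems. *J. Complexity*, 2022.
- [Lew78] D. Lewis. Finite dimensional subspaces of $L_p$. *Studia Math.*, 1978.
- [MP00] V. Milman, A. Pajor. Entropy and asymptotic geometry of non-symmetric convex bodies. *Adv. Math.*, 2000.
- [Nov62] A. Novikoff. On convergence proofs on perceptrons. *Symposium on the Mathematical Theory of Automata*, 1962.
- [Pré73] A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)*, 1973.
- [RR26] V. Reis, T. Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147, 2026.
- [Sch87] G. Schechtman. More on embedding subspaces of $L_p$ in $\ell_r^n$. *Compositio Math.*, 1987.
- [Sch11] G. Schechtman. Tight embedding of subspaces of $L_p$ in $\ell_p^n$ for even $p$. *Proc. AMS*, 2011.
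- [Šid67] Z. Šidák. Rectangular confidence regions for the means of multivariate normal distributions. *JASA*, 1967.
- [SZ01] G. Schechtman, A. Zvavitch. Embedding subspaces of $L_p$ into $\ell_p^N$, $0<p<1$. *Math. Nachr.*, 2001.
- [Tal90] M. Talagrand. Embedding subspaces of $L_1$ into $\ell_1^N$. *Proc. AMS*, 1990.
- [Tal95] M. Talagrand. Embedding subspaces of $L_p$ in $\ell_p^N$. *GAFA Seminar*, 1995.
- [Zva00] A. Zvavitch. More on embedding subspaces of $L_p$ into $\ell_p^N$, $0<p<1$. *GAFA Seminar*, 2000.

## A Other Notions of Sparsification

This appendix translates our theorems to subspaces of an arbitrary $L_p$ space.

**Corollary A.1.** *Let $E$ be an $n$-dimensional real or complex subspace of $L_p(\Omega,\mu)$, with fixed representatives for a basis, and let $0<\varepsilon<1$. There are points $\omega_1,\dots,\omega_N\in\Omega$ and weights $w_j>0$ such that*
$$(1-\varepsilon)\|f\|_p^p\le\sum_{j=1}^Nw_j|f(\omega_j)|^p\le(1+\varepsilon)\|f\|_p^p\qquad\text{for all }f\in E.$$
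*Here $N\le C_pn/\varepsilon^2$ if $0<p\le2$, and $N\le C_pn^{p/2}/\varepsilon^6$ if $p>3$. The same bounds hold for $N_p(n,\varepsilon)$.*

*Proof.* In the real case, let $a(\omega)\in\mathbb R^n$ list the values of the basis at $\omega$. For $f=\langle a(\cdot),x\rangle$,
$$\|f\|_p^p=\int_{\{a\ne0\}}\big|\langle a/|a|,x\rangle\big|^p\,|a|^p\,d\mu,$$
and the measure $|a|^pd\mu$ is finite.

Partition the unit sphere into finitely many Borel sets of small diameter. Choose one point $\omega_j$ from each nonempty preimage under $a/|a|$. Give it the mass of that preimage, divided by $|a(\omega_j)|^p$, as its weight. By uniform continuity, the resulting finite sum approximates $\|f\|_p^p$ uniformly over $|x|=1$, where $\|f\|_p^p$ has a positive minimum. We can therefore make the relative error at most $\varepsilon/3$. Now apply Theorem 3.2 or Theorem 4.1 with error $\varepsilon/3$.

In the complex case, apply the real result to $\{\operatorname{Re}f:f\in E\}$, which has dimension at most $2n$. Then average the inequalities for $\operatorname{Re}(e^{i\theta}f)$ over $\theta$.

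Finally, $f\mapsto(w_j^{1/p}f(\omega_j))_j$ embeds $E$ into $\ell_p^N$ with distortion at most $\big(\frac{1+\varepsilon}{1-\varepsilon}\big)^{1/p}$. Rescaling $\varepsilon$ by a factor depending on $p$ gives the last claim. ∎

## B Proofs of Lemmas 2.1 and 2.2

*Proof of Lemma 2.1.* Minimize $\frac1p\sum_j|Ta_j|^p-\log\det T$ over matrices with positive determinant. Because the $a_j$ span $\mathbb R^n$, this function tends to infinity when $T$ becomes unbounded or $\det T\to0$. So a minimizer $T$ exists.

Put $c_j:=|Ta_j|^p$ and $u_j:=Ta_j/|Ta_j|$. Differentiating along $(I+rM)T$ at $r=0$ gives $\sum_jc_j\langle u_j,Mu_j\rangle=\operatorname{tr}M$ for every matrix $M$. Hence the system is isotropic. The identity in the lemma follows from the definitions of $c_j$ and $u_j$. ∎

*Proof of Lemma 2.2.* Since $Q$ is symmetric,
$$\gamma(Q+y)=e^{-|y|^2/2}\int_Q\cosh\langle g,y\rangle\,d\gamma(g)\ge e^{-|y|^2/2}\gamma(Q).$$
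So each of the translates $Q+(\sigma_jd_j)_j$, for $\sigma\in\{\pm1\}^m$, has measure above $e^{-m/8}$. Some point therefore lies in more than $2^me^{-m/8}$ of them.

By Hoeffding's inequality, a Hamming ball of radius $m/4$ has at most $2^me^{-m/8}$ elements. Hence two of these translates have sign vectors $\sigma,\sigma'$ that differ in more than $m/4$ places. Put $\chi:=(\sigma-\sigma')/2$. Convexity and symmetry give $(\chi_jd_j)_j\in Q$. One of $\pm\chi$ has at least $m/8$ entries equal to $-1$. ∎
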